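\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{claim}[equation]{Claim}
\setlist[enumerate]{label={\upshape(\roman*)}}

\begin{document}

\title{The Oka property for rationally connected varieties}
\author{Claude}
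\date{Autonomous unpublished manuscript}

\begin{abstract}
A question going back to Gromov asks whether every rationally connected projective manifold is an Oka manifold. The cases settled so far rest on algebraic sprays, whose existence forces unirationality. We give a positive answer in general: a smooth complex quasi-projective variety is Oka as soon as each of its points lies on a very free rational curve. In particular, all Fano manifolds are Oka, remain so after the removal of a subvariety of codimension at least two, and are holomorphic images of the affine space of the same dimension. Our sprays are transcendental. They are obtained by smoothing a comb whose teeth are positioned by a fixed point equation.
\end{abstract}
\maketitle

\section{Introduction}

A connected complex manifold $X$ is \emph{Oka} if, for every compact convex subset $K\subset\bC^m$, every holomorphic map from a neighbourhood of $K$ to $X$ is a uniform limit on $K$ of entire maps
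\[
\bC^m\to X.
\]
By the work of Forstneri\v{c} \cite{For06}, \cite[Chapter~5]{For17}, this is equivalent to the full Oka principle for maps from Stein manifolds to $X$. Which projective manifolds are Oka is a central problem of the subject, and the rationally connected ones are the first candidates. The question for them has its origin in \cite[\S3]{Gro89} and is taken up in \cite{CW23} and \cite{AF25}. As we recall in \S\ref{history}, positive answers are available for several classes of unirational varieties. Our main result settles the question, and does not require $X$ to be compact.

\begin{thm}[Theorem~\ref{oka}]\label{main}
Let $X$ be a smooth, connected, quasi-projective complex variety. If every point of $X$ lies on a very free rational curve $\bP^1\to X$, then $X$ is an Oka manifold. In particular, every rationally connected projective manifold is Oka.
\end{thm}

Here a morphism $\varphi\colon\bP^1\to X$ is \emph{very free} if $\varphi^*T_X$ is ample. We single out three features of the theorem and of its proof.

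$\bullet$ No unirationality is assumed. The theorem applies to all Fano manifolds, for instance to every smooth hypersurface of degree at most $n+1$ in $\bP^{n+1}$, and shows that each of them is the image of a holomorphic map from the affine space of the same dimension (Corollary~\ref{consequences}). To our knowledge, even the existence of a dominant holomorphic map from an affine space was open for a general quartic threefold.

$\bullet$ Projective Oka manifolds are elliptic in the holomorphic sense of Gromov, by a theorem of Forstneri\v{c} and L\'arusson \cite{FL25}. Hence every rationally connected projective manifold is elliptic. We make no claim about \emph{algebraic} ellipticity, for which see \cite[Question~4.1]{Zai25}.

$\bullet$ The new ingredient is the following statement, which passes a holomorphic family of rational curves through a given holomorphic map. Its point is that the family does not degenerate at a \emph{prescribed} point $z_0$, however special $f(z_0)$ may be.

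\begin{thm}[Theorem~\ref{sprays}]\label{main-sprays}
Let $X$ be a smooth quasi-projective complex variety, let $f$ be a holomorphic map to $X$ from a neighbourhood of a compact convex set $Q\subset\bC^m$, and let $z_0\in Q$ be such that $f(z_0)$ lies on a very free rational curve. There are an open $\Omega\supset Q$, a $\gamma\in\sO(\Omega)$ with $\gamma(z_0)\ne0$, and a holomorphic map
\[
h\colon\bigl(\{\gamma\neq0\}\times\bP^1\bigr)\cup\bigl(\Omega\times\{2<|t|\le\infty\}\bigr)\to X\qquad\text{with}\qquad h(\cdot,\infty)=f.
\]
The derivatives at $\infty$ of the curves $h(z_0,\cdot)$ obtained in this way span $T_{f(z_0)}X$.
\end{thm}

\subsection{Known cases of the question}\label{history}
The earlier results known to us are as follows.
\begin{enumerate}
\item Homogeneous manifolds are Oka by the work of Grauert. Gromov \cite{Gro89} introduced dominating sprays and treated, among others, the varieties that are Zariski locally affine spaces. Smooth complete uniformly rational varieties were shown to be algebraically elliptic, hence Oka, by Arzhantsev, Kaliman, and Zaidenberg \cite{AKZ24}.
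\item Banecki \cite{Ban24} proved the same for all smooth projective retract rational varieties, and Kaliman \cite{Kal26} removed the projectivity assumption in favour of completeness.
\item Beyond retract rationality, algebraic ellipticity is known for smooth cubic hypersurfaces of dimension at least two by Kaliman and Zaidenberg \cite{KZ25}, and for quartic double spaces by Dvorsky, Kaliman, and Zaidenberg \cite{DKZ26}; see \cite{GM26} for further Fano varieties, and \cite{KM26} for a birational variant of the notion. An algebraic dominating spray makes a variety unirational, so these methods are confined to unirational varieties.
\item For arbitrary rationally connected manifolds, the available results concern sources of dimension one. Campana and Winkelmann \cite{CW23} constructed dense entire curves. Runge approximation for maps from Riemann surfaces is studied by Gournay \cite{Gou12} and by Alarc\'on and Forstneri\v{c} \cite{AF25}.
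\end{enumerate}
None of these cases is used in our proof.

\subsection{Complements of subvarieties}
A companion question is whether the Oka property survives the removal of a closed algebraic subset of codimension at least two. This is classical for affine spaces, and it is proved in \cite{DKZ26} for cubic hypersurfaces and quartic double spaces. Algebraic sprays are ill adapted to it, since their images usually meet the subset. The hypothesis of Theorem~\ref{main}, on the other hand, passes to such complements. We obtain the following, which seems to be new even for rational varieties.

\begin{thm}[Corollary~\ref{consequences}]
If $X$ is a rationally connected projective manifold and $Z\subset X$ is a closed algebraic subset of codimension at least two, then $X\setminus Z$ is Oka.
\end{thm}

\subsection{Outline of the proof of Theorem~\ref{main}}
Kusakabe \cite{Kus17}, \cite{Kus21} discovered that the Oka property may be tested with sprays over individual maps $f$ from convex sets. We prove the form of his criterion that we need in Appendix~\ref{app}. Theorem~\ref{main-sprays} supplies such sprays through the substitution $t=1/(\gamma(z)\zeta)$, which is the rescaling device of \cite[\S3.5]{Gro89}.

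Very free curves through the points near $f(z_0)$ can be chosen in an algebraic family only after an \'etale base change. We realize the \'etale neighbourhood as an open part $H$ of a hypersurface $\{P=0\}$ in a relative affine line (Proposition~\ref{presentation}). Embedding into a relative affine line in order to patch is a device familiar from the study of torsors, see \cite{Lin81} and, for quasi-finite subschemes, \cite[\S4]{GL23}; for us, Chevalley's structure theorem suffices. We then start from the constant map $\bP^1\to\{f(z)\}$, the \emph{handle}, and graft at every root of $P$ the corresponding very free curve, a \emph{tooth}. Such combs are due to Koll\'ar, Miyaoka, and Mori \cite{KMM92}, and using all the conjugate teeth at once to get a single-valued result is Koll\'ar's idea from \cite{Kol99}. Analytic grafting as a tool for approximation appears in \cite{Don93} and \cite{Gou12}.

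The obstacle is that $H$ is not finite over the base: over $f(z_0)$, some roots of $P$ carry no curve at all, and the nearby teeth degenerate and collide. We overcome it by letting the teeth follow the handle. The teeth that do exist over $f(z_0)$ displace the handle slightly, and for a general displacement the remaining roots are carried into $H$. Since the displacement and the positions of the teeth depend on each other, this is a fixed point problem. In \S\ref{patching} we prescribe the displacement by a polynomial $Y$, solve the patching problem up to constants, and record those constants in a new polynomial $\Phi(z,Y)$. The sizes of the teeth are chosen so that $\Phi$ is \emph{bounded} near the degenerate configurations. By the Riemann extension theorem it is holomorphic everywhere, so the equation $Y=\Phi(z,Y)$ can be solved for all $z$. In \S\ref{nondeg} we show that the solution at $z_0$ is nondegenerate.

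\subsection{Notations and conventions}\label{conv}
Varieties are irreducible and defined over $\bC$. The target $X$ has dimension $n\geq1$, and $\bB(r)\subset\bC^n$ is the open Euclidean ball of radius $r$ about $0$. Uniform approximation refers to a complete Riemannian metric on $X$. A map is holomorphic \emph{near} a compact set if it is defined and holomorphic on an open neighbourhood of it. If $f$ is holomorphic near $Q$, a \emph{spray over $f$} is a holomorphic map $S\colon\Omega\times\bC\to X$ with $S(\cdot,0)=f$, for some open $\Omega\supset Q$.

We use the contraction principle in the following form. A holomorphic map from the open ball of radius $R$ about $0$ in a complex Banach space to the concentric ball of radius $R/8$ is, by the Cauchy estimates, a contraction of the closed ball of radius $R/2$. It therefore has a unique fixed point. Being the uniform limit of the iterates of $0$, this point depends holomorphically on any holomorphic parameters.

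\section{Geometric lemmata}\label{geom}

The goal of this section is Proposition~\ref{presentation}, which is the only place where the algebraicity of $X$ is used in an essential way. We begin with two standard facts.

\begin{lemma}\label{veryfree}
Let $X$ be a smooth quasi-projective variety and let $x\in X$.
\begin{enumerate}
\item\label{vf-i} If $X$ is projective and rationally connected, then $x$ lies on a very free rational curve.
\item\label{vf-ii} If $x$ lies on a very free rational curve, then there are very free $\varphi_1,\dots,\varphi_n\colon\bP^1\to X$ with $\varphi_i(0)=x$ such that the $\varphi_i'(0)$ form a basis of $T_xX$. The evaluation $\Hom(\bP^1,X)\to X$ at $0$ is smooth at each $\varphi_i$.
\item\label{vf-iii} If $x$ lies on a very free rational curve and $Z\subset X$ is Zariski closed of codimension $\ge2$ with $x\notin Z$, then $x$ lies on a very free rational curve disjoint from $Z$.
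\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{vf-i}, see \cite{KMM92} or \cite[IV.3.9]{Kol96}. For the rest, let $\varphi$ be very free with $\varphi(0)=x$, so that $H^1(\bP^1,\varphi^*T_X(-k))=0$ for $k\le2$. By \cite[II.1.7 and II.3.5]{Kol96}, the evaluation at $0$ is smooth at $\varphi$, the very free curves sending $0$ to $x$ form a smooth open subscheme $M$ of its fibre, and the maps
\[
M\to T_xX,\quad\varphi\mapsto\varphi'(0),\qquad\text{and}\qquad M\times(\bP^1\setminus\{0\})\to X,\quad(\varphi,w)\mapsto\varphi(w),
\]
are smooth. The first gives \ref{vf-ii}. The preimage of $Z$ under the second has codimension $\geq2$, so it dominates no component of $M$, whence \ref{vf-iii}.
\end{proof}

\begin{lemma}\label{chart}
Let $f$ be a holomorphic map to a complex manifold $X$ defined near a compact convex $Q\subset\bC^m$. There are a convex open $\Omega\supset Q$ and a holomorphic $e\colon\Omega\times\bB(3)\to X$ such that $e(\cdot,0)=f$ and every $e(z,\cdot)$ is an open embedding.
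\end{lemma}

We call such an $e$ a \emph{chart along $f$}.

\begin{proof}
Over a convex open neighbourhood of $Q$, the bundle $f^*T_X$ is trivial by Grauert's theorem, and the graph of $f$ is closed in a Stein open subset of $\bC^m\times X$ by \cite{Siu76}. By Cartan's Theorem~B, a frame of $f^*T_X$ extends from the graph to holomorphic vector fields on this open set that are tangent to the factor $X$. Shrink the neighbourhood of $Q$, and compose the flows of these fields for the times $\mu y_1,\dots,\mu y_n$, where $y\in\bB(3)$ and $\mu>0$ is small.
\end{proof}

\begin{prop}\label{presentation}
Let $X$, $Q$, $f$, and $z_0$ be as in Theorem~\ref{main-sprays}. There are
\begin{itemize}
\item a convex open $\Omega\supset Q$ and a chart $e\colon\Omega\times\bB(3)\to X$ along $f$,
\item polynomials $P(z,y,t)$ and $b(z,y,t)$ in $t$ whose coefficients are bounded holomorphic functions on $\Omega\times\bB(1)$, with $P$ monic, say of degree $d$, and
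\item a holomorphic map $\varphi\colon H\times\bP^1\to X$, where $H:=\{P=0,\ b\ne0\}\subset\Omega\times\bB(1)\times\bC$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item\label{pr-i} The roots of every $P(z,y,\cdot)$ satisfy $|t|<1$, and $|b|\le\min(1,|\partial_tP|)$ for $|t|\le2$. In particular, $H\to\Omega\times\bB(1)$ is a local biholomorphism.
\item\label{pr-ii} For $u=(z,y,t)\in H$ and $|w|<1$ we have
\[
\varphi(u,w)=e\bigl(z,\,y+\psi(u,w)\bigr),\qquad\text{with $\psi$ holomorphic and}\quad|\psi(u,w)|\le|w|.
\]
\item\label{pr-iii} The fibre of $H$ over $(z_0,0)$ consists of exactly $n$ points $u_i^0=(z_0,0,t_i)$, and the vectors $\xi_i:=\partial_w\psi(u_i^0,0)$ form a basis of $\bC^n$.
\item\label{pr-iv} The holomorphic function $R(y):=\prod_\tau b(z_0,y,\tau)$, where $\tau$ runs over the roots of $P(z_0,y,\cdot)$ with multiplicities, is not identically zero on $\bB(1)$.
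\end{enumerate}
\end{prop}

\begin{proof}
Put $x_0:=f(z_0)$. Embed $X$ into $\bP^l$ so that the coordinate $X_0$ does not vanish at $x_0$, and let $\overline X$ be the closure. We work over a neighbourhood $V=\overline X\setminus\{F=0\}$ of $x_0$ contained in $X\cap\{X_0\neq0\}$, where $F$ is a homogeneous polynomial, and we shrink $V$ as needed.

Take $\varphi_1,\dots,\varphi_n$ as in Lemma~\ref{veryfree}\ref{vf-ii}. By \cite[17.16.3]{EGA}, there are \'etale neighbourhoods $(U_i,o_i)\to(V,x_0)$ that lift to $\Hom(\bP^1,X)$ with $o_i\mapsto\varphi_i$. By Chevalley's theorem \cite[18.4.6]{EGA}, we may assume that $U_i$ is open in $\{P_i=0\}\subset V\times\bA^1$ for a monic $P_i\in\sO(V)[T]$ whose derivative does not vanish on $U_i$. As $\sO(V)$ is normal, we may replace $P_i$ by its monic irreducible factor that vanishes at $o_i$. After translating $T$ by constants, the $P_i(x_0,\cdot)$ are pairwise coprime. Set $P_0:=P_1\cdots P_n$ and shrink each $U_i$ so that no $P_j$ with $j\neq i$ vanishes on it. Choose a $b_0\in\sO(V)[T]$ that is nonzero at the $o_i$ and vanishes on $\{P_0=0\}\setminus\bigcup_iU_i$ and at all the other points of $\{P_0=0\}$ over $x_0$. Then
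\[
U:=\{P_0=0,\ b_0\neq0\}
\]
is affine, \'etale over $V$, and dense in $\{P_0=0\}$. It carries a morphism $\chi\colon U\times\bP^1\to X$ such that $\chi(\cdot,0)$ is the projection to $V$ and $\chi(o_i,\cdot)=\varphi_i$. Since $\Pic(U\times\bA^1)=\Pic(U)$, and $\chi^*\sO(1)$ is trivialized by $X_0$ along $w=0$, the restriction of $\chi$ to $U\times\bA^1$ is given by homogeneous coordinates in $\sO(U)[w]$ whose constant terms are $(1,X_1/X_0,\dots,X_l/X_0)$.

Let $e\colon\Omega_1\times\bB(3)\to X$ be a chart along $f$, and choose a convex open $\Omega$ with $Q\subset\Omega\Subset\Omega_1$. As its domain is convex, $e$ lifts to a holomorphic map $\hat e$ to $\bC^{l+1}\setminus\{0\}$. Put $g:=F\circ\hat e$, so that $\{g\neq0\}=e^{-1}(V)$. The pullback of an element of $\sO(V)$ becomes holomorphic on $\Omega_1\times\bB(3)$ after multiplication by a power of $g$. Therefore, for $k$ large, then $k'$ large, and any $\mu,\mu'>0$, the polynomials
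\[
P:=(\mu g^k)^d\,P_0\bigl(e,\,t/(\mu g^k)\bigr)\qquad\text{and}\qquad b:=\mu'g^{k'}\,b_0\bigl(e,\,t/(\mu g^k)\bigr)\cdot\partial_tP,
\]
where $d:=\deg P_0$, have holomorphic coefficients on $\Omega_1\times\bB(3)$, and so does $b/g$. These coefficients are bounded on $\Omega\times\bB(1)$. Taking $\mu$ small, and then $\mu'$ small, we obtain \ref{pr-i}. Property \ref{pr-iv} holds because $U$ is dense in $\{P_0=0\}$ and $e(z_0,\cdot)$ is an open embedding.

The formula $(z,y,t)\mapsto(e(z,y),t/(\mu g^k))$ maps $H$ to $U$, and identifies the fibre of $H$ over $(z_0,0)$ with $\{o_1,\dots,o_n\}$. The pullback to $H$ of any element of $\sO(U)$ becomes bounded after multiplication by a power of $b$, because this is so for $1/g$ and for the pullback of $1/b_0$. Thus, on $H\times\bC$,
\[
\chi(u,w)=\Bigl[\hat e(z,y)+\sum\nolimits_{\nu\geq1}c_\nu(u)w^\nu\Bigr],
\]
where the sum is finite and the $b^Nc_\nu$ are bounded for some $N$. Define $\varphi(u,w):=\chi(u,\mu''b(u)^Nw)$. As $\mu''\to0$, the distance in $\bP^l$ from $\varphi(u,w)\in X$ to $e(z,y)$ tends to $0$, uniformly for $u\in H$ and $|w|<1$. Now $(z,y)\mapsto(z,e(z,y))$ is an open embedding into $\Omega_1\times X$, and $\Omega\times\bB(1)$ is relatively compact in its source. So, for small $\mu''>0$, we have $\varphi=e(z,y+\psi)$ with $\psi$ holomorphic and $|\psi|<1$. Since $\psi(u,0)=0$, the Schwarz lemma gives \ref{pr-ii}. Finally, the differential of $e(z_0,\cdot)$ takes $\xi_i$ to a nonzero multiple of $\varphi_i'(0)$, which proves \ref{pr-iii}.
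\end{proof}

\begin{lemma}\label{lift}
In the situation of Proposition~\ref{presentation}, there is a $c_0\in(0,1/8]$ such that, for every $u=(z,y,\tau)\in H$ with $|y|<1/2$, there is a unique holomorphic map
\[
\bB(c_0|b(u)|^2)\to H,\qquad\eta\mapsto u\langle\eta\rangle,
\]
with $u\langle0\rangle=u$ and with $u\langle\eta\rangle$ lying over $(z,y+\eta)$. The point $u\langle\eta\rangle$ depends holomorphically on $(u,\eta)$.
\end{lemma}

\begin{proof}
Let $M\geq1$ bound the norms of the first and second differentials of $P$ and $b$ in $(y,t)$ for $|y|\le3/4$ and $|t|\le2$. Put $c_0:=1/(8M^2)$ and $\beta:=|b(u)|\le1$. For $|t-\tau|=\beta/(4M)$ and $|\eta|<c_0\beta^2$,
\[
|P(z,y+\eta,t)-\partial_tP(u)(t-\tau)|\le M|\eta|+\tfrac M2|t-\tau|^2<\frac{\beta^2}{4M}\le|\partial_tP(u)(t-\tau)|.
\]
By Rouch\'e's theorem, $P(z,y+\eta,\cdot)$ has exactly one root inside this circle. The root is simple and varies holomorphically with $(u,\eta)$. At this root, $b$ differs from $b(u)$ by at most $\beta/8+\beta/4$, so we obtain a point of $H$. Uniqueness holds because $H\to\Omega\times\bB(1)$ is a local biholomorphism.
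\end{proof}

\section{Patching along moving teeth}\label{patching}

In this section we construct the map $h$ of Theorem~\ref{main-sprays}, see Proposition~\ref{curves}. The inequality $\gamma(z_0)\ne0$ is left to \S\ref{nondeg}.

\subsection{Setup}\label{setup}
We keep the data of Proposition~\ref{presentation} and fix an entire function $a\colon\bC\to\bC^\times$, to be specified in \S\ref{nondeg}. Let $\mathcal Y$ be the space of polynomials in $t$ of degree $<d$ with values in $\bC^n$, normed by $\|Y\|:=\sup_{|t|\le2}|Y(t)|$, and put
\[
\Lambda:=\Omega\times\{Y\in\mathcal Y:\|Y\|<1/2\}.
\]
Let $\lambda=(z,Y)\in\Lambda$. For $\theta\in[0,1]$, the function $t\mapsto P(z,\theta Y(t),t)$ has no zero with $1\le|t|\le2$. Hence $P(z,Y(t),t)$ has exactly $d$ zeros $\tau_1,\dots,\tau_d$ in the unit disc, counted with multiplicities. Set
\[
W(t):=\prod_j(t-\tau_j),\qquad u_j:=(z,Y(\tau_j),\tau_j),\qquad\kappa_j:=b(u_j)\,W'(\tau_j),\qquad G(\lambda):=\prod_j\kappa_j.
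\]
By the residue theorem, the power sums of the $\tau_j$, and then those of the $\kappa_j$, are holomorphic in $\lambda$. So $W$ and $G$ are holomorphic on $\Lambda$. Taking $Y$ constant, we see from Proposition~\ref{presentation}\ref{pr-i} and \ref{pr-iv} that
\begin{equation}\label{Gnonzero}
G(z_0,\cdot)\not\equiv0.
\end{equation}
On the dense open set $\Lambda^*:=\{G\neq0\}$, the $\tau_j$ are distinct, they may locally be numbered so as to be holomorphic in $\lambda$, and the $u_j$ lie in $H$.

The scales of the teeth are the complex numbers
\[
r_j:=4^{-d}c_0\,\kappa_j^2\qquad\text{and}\qquad\eps_j:=\delta\,a(\tau_j)\,r_j,
\]
where $\delta>0$ is a parameter. They are nonzero on $\Lambda^*$. Since $|b(u_j)|\le1$, $|W'(\tau_j)|\le2^{d-1}$, and $|W'(\tau_j)|\le2^{d-2}|\tau_i-\tau_j|$ for $i\ne j$, we have
\begin{equation}\label{scales}
|r_j|\le c_0|b(u_j)|^2\le1/8\qquad\text{and}\qquad8\max(|r_i|,|r_j|)\le|\tau_i-\tau_j|\quad\text{for }i\neq j.
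\end{equation}
In particular, the discs $\{\tau_j+r_js:|s|<2\}$ are pairwise disjoint and contained in $\{|t|<2\}$.

From now on, $C$ denotes constants that may depend on the fixed data but not on $\lambda$ or $\delta$, and $\delta$ is assumed small in terms of the fixed data only.

\subsection{The patching equations}\label{equations}
Let $\lambda\in\Lambda^*$, and let $\eta=(\eta_1,\dots,\eta_d)$ be a tuple of holomorphic maps $\{|s|<2\}\to\bC^n$ with $\|\eta\|:=\max_j\sup|\eta_j|<1$. By \eqref{scales} and Lemma~\ref{lift}, the point $u_j\langle r_j\eta_j(s)\rangle\in H$ is defined. On the annulus $1/2<|s|<2$, put
\[
\Psi_j(s):=\psi\bigl(u_j\langle r_j\eta_j(s)\rangle,\ \eps_j/s\bigr).
\]
Let $\Psi_j=\Psi_j^++\Psi_j^-$ be the Laurent decomposition, where $\Psi_j^+$ is holomorphic for $|s|<2$, and $\Psi_j^-$ is holomorphic for $|s|>1/2$ and vanishes at $\infty$. This decomposition is bounded for the supremum norms, so Proposition~\ref{presentation}\ref{pr-ii} gives
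\begin{equation}\label{Psi}
|\Psi_j|,\ |\Psi_j^+|,\ |\Psi_j^-|\ \le\ C\delta|r_j|.
\end{equation}
The displacement of the handle caused by the $j$-th tooth is $p_j(t):=\Psi_j^-((t-\tau_j)/r_j)$. We set
\[
p:=\sum_jp_j\qquad\text{and}\qquad E_j(s):=\sum_{i\ne j}p_i(\tau_j+r_js)-\Psi_j^+(s)\quad\text{for }|s|<2.
\]

\begin{lemma}\label{local}
For $\lambda\in\Lambda^*$ there is a unique $\eta$ with $\|\eta\|<1$ such that
\begin{equation}\label{eta}
r_j\eta_j(s)=E_j(s)-E_j(0)\qquad\text{for all $j$.}
\end{equation}
It satisfies $\|\eta\|\le C\delta$ and, for a local numbering of the $\tau_j$, depends holomorphically on $\lambda$.
\end{lemma}

\begin{proof}
By \eqref{Psi} and the Cauchy estimates, $|p_i'(t)|\le C\delta$ whenever $|t-\tau_i|\ge|r_i|$. By \eqref{scales}, this applies on the whole disc $\{\tau_j+r_js:|s|<2\}$ for $j\neq i$. Together with the bound on $\Psi_j^+$, it gives $|E_j(s)-E_j(0)|\le C\delta|r_j|$. Thus the holomorphic map
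\[
\eta\longmapsto\bigl((E_j-E_j(0))/r_j\bigr)_j
\]
sends the unit ball into the ball of radius $C\delta$, and \S\ref{conv} applies.
\end{proof}

In what follows, $\Psi_j$, $p_j$, $p$, and $E_j$ are formed with this solution. By uniqueness, renumbering the $\tau_j$ merely renumbers the $\Psi_j$, $p_j$, and $E_j$. The next lemma is the reason for the factor $W'(\tau_j)$ in $\kappa_j$.

\begin{lemma}\label{interpolation}
There is a holomorphic map $\Phi\colon\Lambda\to\mathcal Y$ with $\|\Phi\|\le C\delta$ such that
\[
\Phi(\lambda)(\tau_j)=E_j(0)\qquad\text{for all $\lambda\in\Lambda^*$ and all $j$.}
\]
Moreover, $p$ extends holomorphically to $\Lambda\times\{2<|t|\le\infty\}$, with $|p|\le C\delta$.
\end{lemma}

\begin{proof}
For $\lambda\in\Lambda^*$, define
\[
\Phi(\lambda)(t):=-\sum_i\frac1{2\pi\sqrt{-1}}\oint_{|\sigma-\tau_i|=|r_i|}\Psi_i\Bigl(\frac{\sigma-\tau_i}{r_i}\Bigr)\,\frac{W(\sigma)-W(t)}{\sigma-t}\,\frac{d\sigma}{W(\sigma)}.
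\]
This is a polynomial of degree $<d$ in $t$. It does not depend on the numbering and is holomorphic on $\Lambda^*$. At $t=\tau_j$ the kernel becomes $d\sigma/(\sigma-\tau_j)$. By Cauchy's formula, the $i$-th term, with its sign, then equals $p_i(\tau_j)$ if $i\neq j$ and $-\Psi_j^+(0)$ if $i=j$. Hence $\Phi(\lambda)(\tau_j)=E_j(0)$.

On the $i$-th circle, \eqref{scales} gives
\[
|W(\sigma)|\ge(7/8)^{d-1}|r_i|\,|W'(\tau_i)|\ge(7/8)^{d-1}|r_i|\,|\kappa_i|,
\]
while $(W(\sigma)-W(t))/(\sigma-t)$ is bounded for $|t|\le 2$ by a constant depending only on $d$. By \eqref{Psi}, the $i$-th term has norm at most $C\delta|r_i|/|\kappa_i|\le C\delta$. So $\Phi$ is bounded by $C\delta$ on $\Lambda^*$, and by \eqref{Psi} the same is true of $p$ on $\Lambda^*\times\{2<|t|\le\infty\}$. Both extend across $\{G=0\}$ by the Riemann extension theorem.
\end{proof}

By \S\ref{conv}, for each $z\in\Omega$ there is a unique $Y_z$ with $\|Y_z\|<1/2$ and
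\begin{equation}\label{fixed}
Y_z=\Phi(z,Y_z),
\end{equation}
and $z\mapsto Y_z$ is holomorphic. We put $\gamma(z):=G(z,Y_z)$ and write $p_z$ for the function $p$ at $\lambda=(z,Y_z)$.

\begin{prop}\label{curves}
The map $h(z,t):=e(z,p_z(t))$ on $\Omega\times\{2<|t|\le\infty\}$ satisfies $h(\cdot,\infty)=f$ and extends holomorphically, with values in $X$, over $\{\gamma\ne0\}\times\bP^1$.
\end{prop}

\begin{proof}
The first assertion holds because $p_z(\infty)=0$. Let $\gamma(z)\neq0$, so that $(z,Y_z)\in\Lambda^*$. The formula $e(z,p_z(t))$ makes sense outside the discs $|t-\tau_j|\le|r_j|/2$. On the $j$-th disc we put
\[
h(z,\tau_j+r_js):=\varphi\bigl(u_j\langle r_j\eta_j(s)\rangle,\ \eps_j/s\bigr)\qquad\text{for }|s|<2.
\]
This is holomorphic at $s=0$ as well, since $\eps_j\neq0$ and $\varphi$ is defined on $H\times\bP^1$. By \eqref{fixed} and Lemma~\ref{interpolation}, we have $Y_z(\tau_j)=E_j(0)$. With \eqref{eta}, this gives, for $1/2<|s|<2$,
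\[
Y_z(\tau_j)+r_j\eta_j(s)+\Psi_j(s)=E_j(s)+\Psi_j(s)=p_z(\tau_j+r_js).
\]
By Proposition~\ref{presentation}\ref{pr-ii}, the two formulas for $h$ agree on this annulus. All the data are locally holomorphic in $z$, so $h$ is holomorphic in $(z,t)$.
\end{proof}

\section{Sprays at a prescribed point}\label{nondeg}

We now choose the function $a$ so that the fixed point at $z_0$ is a nondegenerate configuration. This yields the following result.

\begin{thm}\label{sprays}
Let $X$ be a smooth quasi-projective variety, let $f$ be a holomorphic map to $X$ defined near a compact convex $Q\subset\bC^m$, and let $z_0\in Q$ be such that $f(z_0)$ lies on a very free rational curve.
\begin{enumerate}
\item\label{sp-i} There are choices of $a$ and $\delta$ in \S\ref{patching} for which $\gamma(z_0)\neq0$, and the derivatives at $\infty$ of the resulting curves $h(z_0,\cdot)$ span $T_{f(z_0)}X$.
\item\label{sp-ii} The vectors $\partial_\zeta S(z_0,0)$, where $S(z,\zeta)$ runs over the sprays over $f$, span $T_{f(z_0)}X$.
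\end{enumerate}
\end{thm}

\begin{proof}
Part \ref{sp-ii} follows from \ref{sp-i}. Indeed, the map
\[
S(z,\zeta):=h\bigl(z,\,1/(\gamma(z)\zeta)\bigr)
\]
is holomorphic on $\{\gamma\ne0\}\times\bC$ and on $\{|\gamma(z)\zeta|<1/2\}$, and these sets cover $\Omega\times\bC$. So $S$ is a spray over $f$, and $\partial_\zeta S(z_0,0)$ is $\gamma(z_0)$ times the derivative of $h(z_0,\cdot)$ in the coordinate $1/t$ at $\infty$.

For \ref{sp-i}, let $\Sigma$ be the set of roots of $P(z_0,0,\cdot)$ other than the simple roots $t_1,\dots,t_n$. By Proposition~\ref{presentation}\ref{pr-iii}, $b(z_0,0,\cdot)$ vanishes on $\Sigma$. Let $R_0\neq0$ be the lowest homogeneous term of the Taylor series at $0$ of the function $R$ of Proposition~\ref{presentation}\ref{pr-iv}. For $\alpha\in(\bC^\times)^n$, put
\[
v(t):=\sum_{i=1}^n\frac{\alpha_i\xi_i}{t-t_i}.
\]
For each $t_*\in\Sigma$, the map $\alpha\mapsto v(t_*)$ is the restriction of a linear isomorphism. So the condition
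\begin{equation}\label{generic}
R_0(v(t_*))\neq0\qquad\text{for all }t_*\in\Sigma
\end{equation}
holds for a dense set of $\alpha$. Fix such an $\alpha$. Let $r_i^0:=4^{-d}c_0\,(b\,\partial_tP)(u_i^0)^2\neq0$, and take for $a$ the exponential of a polynomial such that $a(t_i)(r_i^0)^2=\alpha_i$ for $i\le n$.

Let $C_1$ be a constant with $\|\Phi\|<C_1\delta$. We let $\delta\to0$ and consider the points $\lambda=(z_0,Y)$ with $\|Y\|<C_1\delta$, among which is $(z_0,Y_{z_0})$. All the estimates below are uniform in these $Y$. Since $W$ tends to $P(z_0,0,\cdot)$, we may number the zeros so that
\begin{itemize}
\item for $i\le n$, we have $\tau_i\to t_i$, $u_i\to u_i^0$, and $r_i\to r_i^0$;
\item for $j>n$, the distance from $\tau_j$ to $\Sigma$ tends to $0$, so that $b(u_j)\to0$ and $r_j\to0$.
\end{itemize}

\begin{claim}\label{asymptotics}
For these $\lambda$ and every $t_*\in\Sigma$, we have
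\[
\Phi(\lambda)(t_*)=\delta v(t_*)+o(\delta)\qquad\text{and}\qquad\lim_{t\to\infty}t\,p(t)=\delta\sum_{i=1}^n\alpha_i\xi_i+o(\delta).
\]
\end{claim}

\begin{proof}[Proof of the claim]
The left sides are continuous in $Y$ by Lemma~\ref{interpolation}, so by \eqref{Gnonzero} we may assume that $\lambda\in\Lambda^*$. By the Cauchy estimates, $\psi(u,w)=w\,\partial_w\psi(u,0)+O(|w|^2)$, uniformly in $u$. Since $\|\eta\|\le C\delta$, it follows for $i\le n$ that
\[
\Psi_i(s)=\delta\,a(t_i)\,r_i^0\,\xi_i/s+o(\delta)\qquad\text{on }1/2<|s|<2,
\]
and hence $p_i(t)=\delta\alpha_i\xi_i/(t-t_i)+o(\delta)$ for $|t-\tau_i|\geq|r_i|$. For $j>n$, the functions $p_j$ and $\Psi_j^+$ are $o(\delta)$ by \eqref{Psi}. So $p=\delta v+o(\delta)$ for $|t|>2$, which gives the second formula. For the first, pick a $j>n$ with $\tau_j=t_*+o(1)$. By \eqref{scales}, the preceding estimates apply at $\tau_j$, so
\[
\Phi(\lambda)(\tau_j)=E_j(0)=\delta v(t_*)+o(\delta).
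\]
It remains to note that the derivative of $\Phi(\lambda)$ is bounded by $C_1\delta$ on the unit disc.
\end{proof}

\begin{claim}\label{nondegenerate}
For small $\delta$, we have $\gamma(z_0)\neq0$.
\end{claim}

\begin{proof}[Proof of the claim]
Write $Y=Y_{z_0}$. We must show that $\kappa_j\neq0$ for all $j$. This is clear for $j\le n$. Let $j>n$, and let $t_*\in\Sigma$ be the point nearest to $\tau_j$. By \eqref{fixed}, Claim~\ref{asymptotics}, and the bound $|Y'|\le C_1\delta$ on the unit disc,
\begin{equation}\label{position}
Y(\tau_j)=\delta v(t_*)+o(\delta).
\end{equation}
By \eqref{generic}, there is a $\rho>0$ such that $R_0$ has no zero on the closed ball of radius $\rho$ about $v(t_*)$. Since $R(\delta y)=\delta^{\deg R_0}(R_0(y)+O(\delta))$ for bounded $y$, the function $R$ has no zero on
\[
B_\delta:=\{y:|y-\delta v(t_*)|<\rho\delta\}
\]
for small $\delta$. Thus, for $y\in B_\delta$, all the roots of $P(z_0,y,\cdot)$ give points of $H$, and in particular are simple. By \eqref{position}, we conclude that $b(u_j)\neq0$.

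It remains to see that $\tau_j$ is a simple zero of $P(z_0,Y(t),t)$. On $B_\delta$ we have a factorization
\[
P(z_0,y,t)=\prod_{k=1}^d(t-\vartheta_k(y))
\]
with holomorphic functions $\vartheta_k$ whose values are pairwise distinct at every point. By the continuity of roots and the connectedness of $B_\delta$, each $\vartheta_k$ stays within $o(1)$ of a single root of $P(z_0,0,\cdot)$. By \eqref{position} and the Cauchy estimates, its differential at $Y(\tau_j)$ is $o(1/\delta)$. Exactly one of the factors $t-\vartheta_k(Y(t))$ vanishes at $\tau_j$, and since $|Y'|\le C_1\delta$ its derivative there is $1+o(1)$. Hence $W'(\tau_j)\ne0$.
\end{proof}

By Claim~\ref{asymptotics}, the derivative of $h(z_0,\cdot)$ at $\infty$ is the image of $\delta\,(\sum_i\alpha_i\xi_i+o(1))$ under the differential of $e(z_0,\cdot)$ at $0$. Applying the two claims to $n$ linearly independent vectors $\alpha$ that satisfy \eqref{generic}, we obtain \ref{sp-i}.
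\end{proof}

\section{The Oka property}

We combine Theorem~\ref{sprays} with the criterion of Appendix~\ref{app} to obtain the main result, and then record its consequences.

\begin{thm}\label{oka}
A smooth quasi-projective complex variety each of whose points lies on a very free rational curve is an Oka manifold. In particular, every rationally connected projective manifold is Oka.
\end{thm}

\begin{proof}
By Theorem~\ref{sprays}\ref{sp-ii}, such a variety satisfies the hypothesis of Theorem~\ref{criterion}. The second assertion follows from the first and Lemma~\ref{veryfree}\ref{vf-i}.
\end{proof}

\begin{cor}\label{consequences}
Let $X$ be a rationally connected projective manifold of dimension $n$, and let $Z\subset X$ be a Zariski closed subset of codimension $\geq2$, possibly empty.
\begin{enumerate}
\item\label{c-i} The manifold $X\setminus Z$ is Oka.
\item\label{c-ii} There is a surjective holomorphic map $\bC^n\to X\setminus Z$.
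\item\label{c-iii} The manifold $X$ is elliptic: there are a holomorphic vector bundle $E$ on $X$ and a holomorphic map $E\to X$ that is the identity on the zero section and whose restriction to each fibre is a submersion at the origin.
\end{enumerate}
\end{cor}

\begin{proof}
Part \ref{c-i} follows from Theorem~\ref{oka} and Lemma~\ref{veryfree}\ref{vf-i} and \ref{vf-iii}. A connected Oka manifold of dimension $n$ is a holomorphic image of $\bC^n$ by \cite[Theorem~1.1]{For17b}, which gives \ref{c-ii}. A projective Oka manifold is elliptic by \cite{FL25}, which gives \ref{c-iii}.
\end{proof}

\begin{eg}
Corollary~\ref{consequences} applies to all smooth projective unirational varieties, and to all Fano manifolds, since these are rationally connected by the theorem of Campana and Koll\'ar--Miyaoka--Mori \cite[V.2.13]{Kol96}. It also applies to compact K\"ahler manifolds of positive holomorphic sectional curvature, which are projective and rationally connected by \cite{Yan18}. For a noncompact example of a different kind, every point of the smooth locus of a log del Pezzo surface lies on a very free rational curve contained in that locus \cite{Xu12}, so the smooth locus is Oka.
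\end{eg}

\appendix

\section{Convex approximation from sprays of rank one}\label{app}

Kusakabe \cite{Kus21} proved that a manifold is Oka if every holomorphic map to it from a compact convex set admits a dominating spray. Theorem~\ref{sprays} gives a spanning family of sprays of rank one instead of a single dominating spray. The variant below is essentially contained in \cite{Kus17} and \cite{Kus21}. For completeness we prove it, by Kusakabe's method and the gluing technique of \cite{For06}.

\begin{thm}\label{criterion}
Let $X$ be a connected complex manifold. Suppose that, for every $m$, every compact convex $Q\subset\bC^m$, every map $f$ to $X$ holomorphic near $Q$, and every $z_0\in Q$, the vectors $\partial_\zeta S(z_0,0)$ of the sprays $S$ over $f$ span $T_{f(z_0)}X$. Then $X$ is Oka.
\end{thm}

We assume this hypothesis throughout the appendix. Two maps $f,f'$ that are holomorphic near $Q$ are \emph{linked near $Q$} if $f'=S(\cdot,1)$ for a spray $S$ over $f$. This relation is symmetric.

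\begin{lemma}\label{chains}
Let $Q$ and $Q^+$ be compact convex sets with $Q$ in the interior of $Q^+$, let $f$ be holomorphic near $Q^+$, and let $\omega>0$. Every $f'$ that is holomorphic near $Q^+$ and sufficiently close to $f$ on $Q^+$ is joined to $f$ by a finite chain of maps, consecutively linked near $Q$, all of which are $\omega$-close to $f$ on $Q$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the closed unit disc. Starting from $S_0:=f$, we choose inductively a spray $S_j(z,\zeta_1,\dots,\zeta_j)$ over $S_{j-1}$, the latter being regarded as a map near the compact convex set $Q^+\times\Delta^{j-1}$. The $\theta_j:=\partial_{\zeta_j}S_j(\cdot,0,\dots,0)$ are sections of $f^*T_X$ over the interior of $Q^+$. If $\theta_1,\dots,\theta_{j-1}$ fail to span the fibre at some point of $Q$, the hypothesis lets us choose $S_j$ with $\theta_j$ outside their span at that point. An ascending chain of coherent subsheaves of $f^*T_X$ is stationary near $Q$, so the process ends: for some $N$, the sections $\theta_1,\dots,\theta_N$ generate $f^*T_X$ near $Q$.

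These sections are the partial derivatives of $S_N$ at $\zeta=0$, and the surjection $\sO^N\to f^*T_X$ splits over a convex neighbourhood of $Q$. By the inverse function theorem, every $f'$ close to $f$ on $Q^+$ has the form $S_N(z,\zeta(z))$ near $Q$, where $\zeta(z)$ is holomorphic and tends to $0$ uniformly on $Q$ as $f'\to f$. The maps $S_j(z,\zeta_1(z),\dots,\zeta_j(z))$ for $0\le j\le N$ form the required chain, because $S_j$ is entire in its last variable.
\end{proof}

\begin{lemma}\label{splitting}
Let $D\subset\bC^m$ be a bounded strictly convex domain with smooth boundary, write $x:=\operatorname{Re}z_1$, and let $x_1<x_2$ and $\rho>0$. Put $D':=D\cap\{x<x_2\}$ and $D'':=D\cap\{x>x_1\}$. For every holomorphic $c\colon(D'\cap D'')\times\bB(2\rho)\to\bC^n$ of sufficiently small supremum norm $\|c\|$, there are holomorphic maps $\alpha\colon D'\times\bB(\rho)\to\bC^n$ and $\beta\colon D''\times\bB(\rho)\to\bC^n$ of norm $O(\|c\|)$ such that
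\[
\alpha(z,y)+c\bigl(z,y+\alpha(z,y)\bigr)=\beta(z,y)\qquad\text{on }(D'\cap D'')\times\bB(\rho).
\]
\end{lemma}

\begin{proof}
On $D$ there is a linear operator $\mathsf R$, bounded for the supremum norms, that solves the $\bar\partial$-equation for bounded smooth closed $(0,1)$-forms \cite[\S2.2]{HL84}. Let $\chi(x)$ be a smooth function equal to $0$ near $(-\infty,x_1]$ and to $1$ near $[x_2,\infty)$. A bounded holomorphic map $q$ on $(D'\cap D'')\times\bB(\rho)$ equals $q'-q''$, where
\[
q':=\chi q-\mathsf R(q\,\bar\partial\chi)\qquad\text{and}\qquad q'':=(\chi-1)q-\mathsf R(q\,\bar\partial\chi),
\]
with the products extended by zero and with $y$ treated as a parameter. These maps are holomorphic on $D'\times\bB(\rho)$ and $D''\times\bB(\rho)$, respectively, and have norm $O(\|q\|)$. For $\|\alpha\|<\rho$, put $q_\alpha(z,y):=c(z,y+\alpha(z,y))$. By \S\ref{conv}, the map $\alpha\mapsto-q_\alpha'$ has a fixed point when $\|c\|$ is small. We take this $\alpha$ and $\beta:=-q_\alpha''$.
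\end{proof}

\begin{prop}\label{halfspace}
Let $L\subset\bC^m$ be compact convex, and let $K\neq\emptyset$ be its intersection with a closed real half-space. Every map $f$ to $X$ that is holomorphic near $K$ is a uniform limit on $K$ of maps that are holomorphic near $L$.
\end{prop}

\begin{proof}
We may assume that $K=L\cap\{x\le0\}$, where $x=\operatorname{Re}z_1$. Let $e\colon\Omega\times\bB(3)\to X$ be a chart along $f$ (Lemma~\ref{chart}). Choose a bounded strictly convex domain $D\supset L$ with smooth boundary, and an $\ell>0$, such that $\overline{D_\ell}\subset\Omega$, where $D_k:=D\cap\{x<k\}$. Put $Q:=\overline{D_\ell}\times\overline{\bB(2)}$, and fix a $z_*\in K$. For $\theta\in[0,1]$, the maps
\[
e_\theta(z,y):=e(z_*+\theta(z-z_*),\,y)
\]
are holomorphic on $\Omega\times\bB(3)$, are open embeddings in $y$, and depend continuously on $\theta$. By Lemma~\ref{chains} and the connectedness of $[0,1]$, there is a chain $e^0,\dots,e^N$ of maps, consecutively linked near $Q$, with $e^0=e_0$ and $e^N=e$, such that each $e^j$ is close enough to some $e_\theta$ for $e^j(z,\cdot)$ to be an open embedding of $\bB(3/2)$ for all $z\in\overline{D_\ell}$.

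We show by induction on $j$ that, for every $k\in(0,\ell)$, the map $e^j$ is a uniform limit on $D_k\times\bB(4^{-j})$ of holomorphic maps $D\times\bB(4^{-j})\to X$. For $j=N$, setting $y=0$ then proves the proposition. For $j=0$ the assertion is clear, as $e^0$ does not depend on $z$.

Assume it for $j$. Put $\rho:=4^{-j-1}$, choose $k<x_1<x_2<\ell$, and define $D'$ and $D''$ as in Lemma~\ref{splitting}. There are holomorphic maps $B_\nu\colon D\times\bB(4\rho)\to X$ that tend to $e^j$ uniformly on $D'\times\bB(4\rho)$. Let $S$ be a spray over $e^j$ with $S(\cdot,1)=e^{j+1}$. By Runge's theorem in one variable, there are polynomials $q_\nu(z_1)$ that tend uniformly to $1$ on $D_k$ and to $0$ on $D'\cap D''$. The maps
\[
A_\nu(z,y):=S(z,y,q_\nu(z_1))
\]
are holomorphic on $D'\times\bB(2)$, and tend uniformly to $e^{j+1}$ over $D_k$ and to $e^j$ over $D'\cap D''$. Since $e^j$ is an open embedding in $y$, the inverse function theorem gives, for large $\nu$,
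\[
A_\nu(z,y)=B_\nu(z,y+c_\nu(z,y))\qquad\text{on }(D'\cap D'')\times\bB(2\rho),
\]
with $c_\nu$ holomorphic and $\|c_\nu\|\to0$. Let $\alpha_\nu$ and $\beta_\nu$ be given by Lemma~\ref{splitting}. Then $A_\nu(z,y+\alpha_\nu)$ and $B_\nu(z,y+\beta_\nu)$ agree over $D'\cap D''$, so they glue to a holomorphic map $D\times\bB(\rho)\to X$. As $\alpha_\nu\to0$, these maps tend to $e^{j+1}$ uniformly on $D_k\times\bB(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Let $f$ be holomorphic near a compact convex set $K\subset\bC^m$. Enlarging $K$ slightly, we may assume that it is a polytope. It is then cut out of any cube $L\supset K$ by finitely many half-spaces. Removing them one at a time, we see from Proposition~\ref{halfspace} that $f$ is a uniform limit on $K$ of maps holomorphic near $L$. We repeat this along an exhaustion of $\bC^m$ by cubes, with errors of arbitrarily small sum. Since the metric on $X$ is complete, the resulting maps converge locally uniformly to an entire map that is as close to $f$ on $K$ as we wish.
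\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[AF25]{AF25} A.~Alarc\'on and F.~Forstneri\v{c}, \emph{Oka-1 manifolds}, Math. Z. \textbf{311} (2025).

\bibitem[AKZ24]{AKZ24} I.~Arzhantsev, S.~Kaliman, and M.~Zaidenberg, \emph{Varieties covered by affine spaces, uniformly rational varieties and their cones}, Adv. Math. \textbf{437} (2024), 109449.

\bibitem[Ban24]{Ban24} J.~Banecki, \emph{Retract rational varieties are uniformly retract rational}, arXiv:2411.17892.

\bibitem[CW23]{CW23} F.~Campana and J.~Winkelmann, \emph{Dense entire curves in rationally connected manifolds}, Algebr. Geom. \textbf{10} (2023).

\bibitem[DKZ26]{DKZ26} A.~Dvorsky, S.~Kaliman, and M.~Zaidenberg, \emph{Algebraic ellipticity of quartic double spaces}, arXiv:2610.07260.

\bibitem[Don93]{Don93} S.~K.~Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. \textbf{3} (1993), 179--200.

\bibitem[EGA]{EGA} A.~Grothendieck and J.~Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES \textbf{32} (1967).

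\bibitem[FL25]{FL25} F.~Forstneri\v{c} and F.~L\'arusson, \emph{Every projective Oka manifold is elliptic}, arXiv:2502.20028.

\bibitem[For06]{For06} F.~Forstneri\v{c}, \emph{Runge approximation on convex sets implies the Oka property}, Ann. of Math. (2) \textbf{163} (2006), 689--707.

\bibitem[For17a]{For17} F.~Forstneri\v{c}, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Ergeb. Math. Grenzgeb. (3), vol.~56, Springer, 2017.

\bibitem[For17b]{For17b} F.~Forstneri\v{c}, \emph{Surjective holomorphic maps onto Oka manifolds}, Complex and symplectic geometry, Springer INdAM Ser., vol.~21, Springer, 2017, 73--84.

\bibitem[GL23]{GL23} N.~Guo and F.~Liu, \emph{Grothendieck--Serre for constant reductive group schemes}, arXiv preprint, 2023.

\bibitem[GM26]{GM26} \emph{Algebraic ellipticity of Gushel--Mukai fourfolds and Verra-type varieties}, preprint, arXiv:2612.42305.

\bibitem[Gou12]{Gou12} A.~Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012), 311--351.

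\bibitem[Gro89]{Gro89} M.~Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. \textbf{2} (1989), 851--897.

\bibitem[HL84]{HL84} G.~M.~Henkin and J.~Leiterer, \emph{Theory of functions on complex manifolds}, Monogr. Math., vol.~79, Birkh\"auser, 1984.

\bibitem[Kal26]{Kal26} S.~Kaliman, \emph{A remark on Banecki's theorem}, arXiv:2608.07843.

\bibitem[KM26]{KM26} Y.~Kusakabe and T.~Miyazaki, \emph{Meromorphic approximation of holomorphic maps into algebraically elliptic projective varieties}, arXiv:2610.32384.

\bibitem[KMM92]{KMM92} J.~Koll\'ar, Y.~Miyaoka, and S.~Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. \textbf{1} (1992), 429--448.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3), vol.~32, Springer, 1996.

\bibitem[Kol99]{Kol99} J.~Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. (2) \textbf{150} (1999), 357--367.

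\bibitem[Kus17]{Kus17} Y.~Kusakabe, \emph{Dense holomorphic curves in spaces of mappings and applications to universal maps}, Internat. J. Math. \textbf{28} (2017), 1750028.

\bibitem[Kus21]{Kus21} Y.~Kusakabe, \emph{Elliptic characterization and localization of Oka manifolds}, Indiana Univ. Math. J. \textbf{70} (2021), 1039--1054.

\bibitem[KZ25]{KZ25} S.~Kaliman and M.~Zaidenberg, \emph{Algebraic Gromov's ellipticity of cubic hypersurfaces}, Proc. Steklov Inst. Math. \textbf{329} (2025).

\bibitem[Lin81]{Lin81} H.~Lindel, \emph{On the Bass--Quillen conjecture concerning projective modules over polynomial rings}, Invent. Math. \textbf{65} (1981), 319--323.

\bibitem[Siu76]{Siu76} Y.-T.~Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. \textbf{38} (1976), 89--100.

\bibitem[Xu12]{Xu12} C.~Xu, \emph{Strong rational connectedness of surfaces}, J. Reine Angew. Math. \textbf{665} (2012), 189--205.

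\bibitem[Yan18]{Yan18} X.~Yang, \emph{RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. \textbf{6} (2018), 183--212.

\bibitem[Zai25]{Zai25} M.~Zaidenberg, \emph{Algebraic Gromov ellipticity: a brief survey}, Taiwanese J. Math. (2025).

\end{thebibliography}

\end{document}
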